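# Laminarity of Weak Solutions to the Homogeneous Complex Monge–Ampère Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a plurisubharmonic function on an open subset of $\mathbb C^n$ with $(dd^cu)^n=0$. When $u$ is $C^3$, the current $(dd^cu)^{n-1}$ is an integral of complex curves on which $u$ is harmonic. Dujardin showed that this can fail when $u$ is $C^{1,\alpha}$ for every $\alpha<1$.

We prove that it holds whenever $u$ is Hölder continuous and $\Delta u\in L^p$ for some $p>n-1$. This covers all $C^{1,1}$ solutions, including weak geodesics between Kähler metrics. The proof applies the minimum principle to the radius of a mean value.

## 1. Introduction

A convex function with vanishing Monge–Ampère measure is affine along a segment through each point, however rough it is. In the complex case the role of the segment is played by a holomorphic disc on which the function is harmonic. If $u$ is plurisubharmonic and $C^3$, and its complex Hessian has rank $n-1$, then such discs form the Monge–Ampère foliation of Bedford–Kalka [BK].

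The solutions of $(dd^cu)^n=0$ that occur in practice are often no better than $C^{1,1}$. The kernel of the Hessian is then only a measurable field of lines, and the Frobenius theorem does not apply.

<center>*</center>

Some regularity is needed. Dujardin [Du2] constructed solutions in $\mathbb C^2$ that are $C^{1,\alpha}$ for all $\alpha<1$ and for which the support of $dd^cu\neq0$ contains no disc. This leaves the problem of whether discs exist for solutions with two derivatives. It appears as a question of Dujardin in the list [DGZ, §1.1.2], where it is posed even for $n=2$ and $u\in C^{2,\alpha}$. We solve it here, in every dimension, for solutions with two weak derivatives.

**Definition.** A *harmonic disc* for $u$ is an embedded holomorphic disc, not necessarily closed, on which $u$ is harmonic. A positive current $S$ of bidimension $(1,1)$ is *woven* by a family of discs if locally
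$$S=\int [D]\,d\lambda(D)$$
for a $\sigma$-finite measure $\lambda$ on that family. It is *laminar* if the discs can be chosen so that no two have an isolated point of intersection.

**Main Theorem** (Laminarity in the Sobolev Case). *Let $n\ge2$ and let $u$ be plurisubharmonic on an open subset of $\mathbb C^n$, such that*

1. *$(dd^cu)^n=0$,*
2. *$u$ is locally Hölder continuous,*
3. *$\Delta u\in L^p_{\rm loc}$ for some $p>n-1$.*

*Then $(dd^cu)^{n-1}$ is woven by harmonic discs, and it is laminar if $n=2$. In particular, a harmonic disc passes through almost every point at which the complex Hessian of $u$ has rank $n-1$.*

Hypotheses (2) and (3) hold if $\Delta u$ is locally bounded. Dujardin's examples show that (3) cannot be dropped, and "almost every" cannot be replaced by "every" even for $C^{1,1}$ solutions (Section 3.3). For $C^2$ solutions it can, by a separate and elementary argument (Theorem 7.1).

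<center>*</center>

The proof runs as follows. We approximate $(dd^cu)^{n-1}$ by the common zeros of $n-1$ random holomorphic functions in the Bergman space with weight $e^{-ku}$. These curves have area of order $k^{n-1}$. Discs survive in the limit if their total curvature has the same order. For this the Bergman potential must approximate $u$ in energy with error $O(1/k)$, whereas the standard error is $O(\log k/k)$.

We remove the logarithm using the classical minimum principle, which Ross and Witt Nyström [RW2] extend to convex subequations: a differential inequality passes to the marginal function when one minimises over a variable in which the function is convex. Our variable is the logarithm of the radius in a mean value inequality. The best radius depends on the point, through the local size of $\Delta u$, and the minimum principle shows that the optimised bound is still plurisubharmonic. We can therefore compare it with $u$ along the current $(dd^cu)^{n-1}$, and this gains a full power of $k$ in the upper bound for the Bergman kernel. The case of [RW2] that we need is Kiselman's [Ki]. The matching lower bound comes from Berndtsson's integral form of the minimum principle.

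**Comparison with other work:** Foliations are known for special data, notably in Lempert's work on convex domains [Le] and Donaldson's perturbation theorem [Do1]. Kruzhilin [Kr] studied the foliation for Hartogs domains. Chen–Tian [CT] studied partial foliations by discs attached to the boundary, and the examples of [RW1] show that such discs can miss an open set. Our discs are local. We know of no earlier result that produces them for general $C^{1,1}$ solutions, even when $n=2$. A survey is given in [DG].

That a bound on genus or curvature gives discs in the limit is due to Bedford–Lyubich–Smillie, Dujardin, de Thélin and Dinh [BLS, Du1, dT, Di]. We prove the averaged version that we need. The marginal function of Section 4.1 is the Kiselman–Legendre transform used by Demailly [De], and the random zero sets follow Shiffman–Zelditch [SZ]. Proposition 4.3 combines convexity arguments of Donaldson [Do2], Berndtsson [Be2] and Berman [Bm]. An $O(1/k)$ bound for the Monge–Ampère mass of Bergman geodesics with smooth endpoints is in Phong–Sturm [PS].

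**Possible Extensions and Future Directions:** We say nothing about points where the rank is less than $n-1$, and for $n\ge3$ we do not prove that the discs are disjoint. We also do not know whether the exponent $n-1$ can be lowered.

**Organization:** Section 2 collects the results we quote and Section 3 gives examples. Section 4 constructs approximations of $u$ from above and below. Section 5 reduces the Main Theorem first to the existence of curves with controlled curvature, and then to two estimates on Bergman potentials. These are proved in Section 6. Section 7 treats the $C^2$ case.

## 2. Maximal Functions and Bergman Kernels

We write
$$m=n-1,\qquad dd^c=\tfrac{i}{2\pi}\partial\bar\partial,\qquad \beta=dd^c|x|^2,\qquad S=(dd^cu)^m .$$
The ball of radius $R$ about the origin is $B_R$. For a function $g$ on $\mathbb C^n$, we let $g_t(x)$ be its mean over the ball $B(x,t)$. The *kernel* of a Hilbert space of holomorphic functions is $\sum|s_j|^2$, where $(s_j)$ is an orthonormal basis. Constants $C,c>0$ may depend on $u$, but never on the large integer $k$.

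We use the Bedford–Taylor theory [BT] of continuous plurisubharmonic (psh) functions. Wedge products are continuous under locally uniform convergence, and their local masses are bounded in terms of sup norms. Integration by parts and slicing are therefore justified by mollification. The equation $(dd^cu)^n=0$ says that $u$ is *maximal*: on a relatively compact open set, a psh function that lies below $u$ at the boundary lies below $u$ inside.

### 2.1. Quoted results

**Theorem 2.1** (Minimum principle [Ki], [RW2]). *Let $G(x,\zeta)$ be psh on $\mathbb C^n\times\{0<|\zeta|<\epsilon\}$ and independent of $\arg\zeta$. Then $\inf_\zeta G(x,\zeta)$ is psh.*

**Theorem 2.2** (Berndtsson [Be1]). *Let $U\subset\mathbb C$ be open and let $\phi$ be psh on $U\times\mathbb C^m$. If $K_s$ is the kernel of the entire functions in $L^2(e^{-\phi(s,\cdot)})$, then $\log K_s(w)$ is psh in $(s,w)$.*

**Theorem 2.3** (Ohsawa–Takegoshi [OT]). *Let $\phi$ be psh on $B_4$ and let $H$ be an affine subspace, possibly a point. Every holomorphic $f$ on $H\cap B_4$ has a holomorphic extension $F$ with $\int_{B_4}|F|^2e^{-\phi}\le C_n\int_{H\cap B_4}|f|^2e^{-\phi}$.*

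On $\mathbb C^m\subset\mathbb P^m$ put $\rho=\log(1+|w|^2)$, $\omega=dd^c\rho$ and $\omega_\varphi=\omega+dd^c\varphi$, so that $\int\omega^m=1$. A *subgeodesic* is a bounded family $\varphi^t$ for which $\rho+\varphi^{\operatorname{Re}s}$ is psh in $(s,w)$.

**Theorem 2.4** (Energy; see [BBGZ], [Be3]). *There is a functional $E$ on bounded $\omega$-psh functions with $E(0)=0$ and*
$$E(\psi)-E(\varphi)=\frac1{m+1}\sum_{j=0}^m\int(\psi-\varphi)\,\omega_\psi^j\wedge\omega_\varphi^{m-j}\le\int(\psi-\varphi)\,\omega_\varphi^m. \tag{2.1}$$
*It is convex along subgeodesics. For each $\varphi$ there is a subgeodesic $(\varphi^t)_{0\le t\le1}$ from $0$ to $\varphi$, uniformly Lipschitz in $t$, with $E(\varphi^t)=tE(\varphi)$.*

### 2.2. Normalisation

**Lemma 2.5.** *It suffices to prove the conclusion of the Main Theorem on $B_{1/2}$, for a psh function $u$ on $\mathbb C^n$ that satisfies (2) and (3), is maximal on $B_5$, and equals $\log(1+|x|^2)$ outside $B_7$.*

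*Proof.* The statement is local, so after translating and dilating we may assume that $u$ is defined near $\overline B_7$. Multiply $u$ by a small positive constant and add a constant, so that $|u-\log37|<1/20$ there. A regularised maximum of $u$ and $\log(1+|x|^2)$ then equals the first function on $B_5$ and the second near $\partial B_7$.

Its Laplacian is at most $C(1+\Delta u+|\nabla u|^2)$. This lies in $L^p_{\rm loc}$ by the Gagliardo–Nirenberg inequality, since $u$ is bounded and in $W^{2,p}_{\rm loc}$. ∎

We assume this normalisation in Sections 4 to 6.

**Lemma 2.6.** *The coefficients of $S$ are locally integrable and, up to a constant, form the adjugate of $(u_{i\bar j})$. Almost everywhere in $B_5$ this adjugate has rank at most one, and it is nonzero exactly where $(u_{i\bar j})$ has rank $m$.*

*Proof.* The complex Hessians of the mollifications of $u$ converge in $L^m_{\rm loc}$ and almost everywhere. This gives the first statement. By Fatou's lemma it also gives $\det(u_{i\bar j})=0$ almost everywhere in $B_5$. ∎

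## 3. Examples

### 3.1. Example I

Let $(X,\omega_0)$ be a compact Kähler manifold of dimension $m$. The weak geodesic $\varphi$ between two Kähler potentials solves $(\omega_0+dd^c\varphi)^{m+1}=0$ on $X\times\{0<\operatorname{Re}s<1\}$, and has bounded Laplacian by Chen's theorem [Ch].

The Main Theorem applies to local potentials. So almost every point, for the measure $(\omega_0+dd^c\varphi)^m\wedge dd^c|s|^2$, lies on a local holomorphic graph over the $s$-plane along which $\omega_0+dd^c\varphi$ vanishes. The Kähler class need not be rational.

### 3.2. Example II

The solution of the homogeneous Dirichlet problem in a ball with $C^2$ boundary values is locally $C^{1,1}$ [BT]. So is the pluricomplex Green function of a smooth strictly pseudoconvex domain, away from its pole [Bl]. The Main Theorem applies to both.

### 3.3. Example III

This example is due to Sibony (see [DG]). Let $X$ be a compact subset of the unit sphere whose polynomial hull $\widehat X\neq X$ contains no disc. Solve the homogeneous Dirichlet problem with smooth nonnegative data vanishing exactly on $X$.

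The solution $u\ge0$ is locally $C^{1,1}$, and $\{u=0\}=\widehat X$. A harmonic disc through a point of $\widehat X$ would lie in $\widehat X$, so there is none.

## 4. Approximations

Throughout we set $\epsilon=k^{-1/2}$.

### 4.1. The marginal function of the means

Define
$$\Phi(x)=\inf_{0<t<\epsilon}\Big\{u_t(x)+\frac{2n+2}{k}\log\frac\epsilon t\Big\}.$$

**Proposition 4.1.** *The function $\Phi$ is continuous and psh. Moreover*
$$0\le\Phi-u\le C\frac{\log k}k\ \text{ on }B_4,\qquad \int_{B_4}(\Phi-u)\,S\wedge\beta\le\frac Ck .$$

*Proof.* The function $u_{|\zeta|}(x)$ is the mean of $u(x+\zeta\xi)$ over $\xi\in B_1$, so it is psh in $(x,\zeta)$. Since $\log|\zeta|$ is harmonic for $\zeta\ne0$, Theorem 2.1 shows that $\Phi$ is psh. It is continuous as the infimum of an equicontinuous family, and $\Phi\ge u$. If $\alpha\le1$ is a Hölder exponent of $u$, the choice $t=k^{-1/\alpha}$ gives the uniform bound.

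Let $M=2+\sup_{t<1}(\Delta u)_t$, which lies in $L^p(B_4)$ by the maximal theorem. The mean of $u$ over the sphere of radius $t$ has $t$-derivative $\frac t{2n}(\Delta u)_t$. Hence $u_t-u\le t^2M$. Choosing $t=\epsilon M(x)^{-1/2}$ gives
$$k(\Phi-u)\le1+(n+1)\log M\le CM^{p-m}.$$
As $S\wedge\beta\le CM^m\,dV$, the integral bound follows. ∎

### 4.2. Approximation from above by maximal functions

Let $h$ equal $\Phi$ outside $B_3$, and inside $B_3$ let it be the maximal function with boundary values $\Phi$. Because $\Phi$ is continuous and psh, so is $h$, and $h\ge\Phi$ [BT].

**Proposition 4.2.** *We have*
$$0\le h-u\le C\frac{\log k}k\ \text{ on }B_3,\qquad\int_{B_3}(h-u)\,S\wedge\beta\le\frac Ck .$$

*Proof.* The first bound holds on $\partial B_3$, and hence inside by maximality of $u$.

For the second, take $0\le\chi\in C_c^\infty(B_4)$ equal to $16-|x|^2$ on $B_3$. Since $dd^cu\wedge S=0$ and $h$ is psh on all of $B_4$,
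$$0\le\int(h-u)\,dd^c\chi\wedge S\le-\int_{B_3}(h-u)\,S\wedge\beta+C\int_{B_4\setminus B_3}(\Phi-u)\,S\wedge\beta .$$
Now apply Proposition 4.1. ∎

### 4.3. Approximation on hyperplanes

Let $\varphi$ be a bounded $\omega$-psh function on $\mathbb P^m$. The entire functions with $\int|f|^2e^{-k(\varphi+\rho)}\omega^m<\infty$ are the polynomials of degree at most $k$. This space has dimension $N=\binom{k+m}m$. Let $K_\varphi$ be its kernel and put
$$q(\varphi)=\frac1k\log\frac{K_\varphi}N-\rho .$$
This is a smooth $\omega$-psh function. Unitary invariance gives $q(0)=0$, and summing over an orthonormal basis gives
$$\int e^{k(q(\varphi)-\varphi)}\omega^m=1. \tag{4.1}$$

**Proposition 4.3** (Bergman approximation does not lower the energy). *We have $E(q(\varphi))\ge E(\varphi)$.*

*Proof.* Take $\varphi^t$ from Theorem 2.4 and put $q^t=q(\varphi^t)$. The form $\omega^m$ is a constant multiple of $e^{-(m+1)\rho}dV$. So Theorem 2.2, applied to the weight $k\varphi^{\operatorname{Re}s}+(k+m+1)\rho$, shows that $q^t$ is a subgeodesic. Thus $E(q^t)$ is convex, and it vanishes at $t=0$.

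Keep $k$ fixed and let $t\to0$. The Gram matrix of a fixed basis changes by $O(t)$, so $q^t=O(t)$ in $C^2$. Using (2.1), then (4.1), then (2.1) again,
$$E(q^t)=\int q^t\omega^m+O(t^2)=\int\varphi^t\omega^m+O(t^2)\ge tE(\varphi)+O(t^2).$$
By convexity $E(q^1)\ge E(q^t)/t$, and the result follows. ∎

Let $\mathcal H$ be the space of holomorphic functions on $B_4$ with $\|f\|^2=\int_{B_4}|f|^2e^{-ku}dV<\infty$, and let $\widehat K$ be its kernel. For $|a|<2$ write $H_a=\{x_1=a\}$.

**Corollary 4.4.** *There is a continuous psh function $b_a$ on $H_a$ such that*

1. *$b_a\ge u-m\frac{\log k}k$,*
2. *$k^me^{kb_a}\le C\widehat K$ on $H_a\cap B_4$,*
3. *$\int_{H_a}(u-b_a)^+(dd^cb_a)^m\le I(a)/k$ for almost every $a$,*

*where $I$ is integrable on $\{|a|<2\}$ and independent of $k$.*

*Proof.* By Lemma 2.5, the function $\varphi=u(a,\cdot)-\rho$ is continuous and $\omega$-psh on $\mathbb P^m$, and smooth near infinity. Put
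$$q=q(\varphi),\qquad q^-=\max\Big(q,\varphi-m\frac{\log k}k\Big),\qquad q^+=\max(q,\varphi),\qquad b_a=q^-+\rho .$$
Then (1) is clear. Theorem 2.3 gives $\widehat K\ge cK_\varphi$ and $\widehat K\ge ce^{ku}$ on $H_a\cap B_4$. This proves (2), since $N\ge k^m/m!$.

For almost every $a$ we have $u(a,\cdot)\in W^{2,p}_{\rm loc}$, and $\omega_\varphi^m=\tau\omega^m$ with $\tau\le C(1+(\Delta u)^m1_{B_7})$. As $p>m$, the function
$$I(a)=n\Big(1+\int\tau\log^+\tau\;\omega^m\Big)$$
is integrable. The inequality $s^+\tau\le e^s+\tau\log^+\tau$ and (4.1) give $nk\int(q-\varphi)^+\omega_\varphi^m\le I(a)$.

Now $q^-\le q^+$, and $E(q^-)\ge E(q)\ge E(\varphi)$ by Proposition 4.3. Hence (2.1) gives
$$\int(q^+-q^-)\,\omega_{q^-}^m\le n\big(E(q^+)-E(q^-)\big)\le n\big(E(q^+)-E(\varphi)\big)\le\frac{I(a)}k .$$
Since $(\varphi-q^-)^+\le q^+-q^-$, this proves (3). ∎

## 5. Reductions

### 5.1. Reduction to curves of controlled curvature

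We write $\mathrm{II}$ for the second fundamental form of a curve and $\mathbb E$ for expectation.

**Proposition 5.1.** *Suppose that for each large $k$ there is a random smooth complex curve $\Sigma$, closed in $B_1$, such that*

1. *$k^{-m}\,\mathbb E[\Sigma]\to S$ as currents on $B_1$,*
2. *$\mathbb E\int_\Sigma|\mathrm{II}|^2\le Ck^m$.*

*Then the conclusion of the Main Theorem holds on $B_{1/2}$.*

*Proof.* By Lemma 2.6 and Fubini's theorem, we can choose unitary coordinates $(z,w)\in\mathbb C\times\mathbb C^m$ such that $S\wedge dd^c|z|^2>0$ at almost every point where $S\ne0$.

For $j\ge1$, a *sheet of generation $j$* is a holomorphic graph $w=g(z)$ contained in $\overline B_{3/4}$, over an open dyadic square of side $2^{-j}$, with $|g'|\le j$. These sheets form a compact space under uniform convergence, on which $D\mapsto[D]$ is continuous.

Two sheets contained in $\Sigma$ are nested or disjoint, so the maximal ones are disjoint. Let $\lambda_{j,k}$ be $k^{-m}$ times the expected counting measure of the maximal sheets of generation $j$ in $\Sigma$. Its mass is at most $C4^j$ by (1). Pass to a subsequence along which $\lambda_{j,k}\to\lambda_j$ for every $j$. Then
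$$S':=\sum_j\int[D]\,d\lambda_j(D)\le S .$$

**Claim I:** $S'=S$ on $B_{1/2}$.

Fix small $r,\theta>0$, and let $Z\subset\Sigma$ be the exceptional set of Lemma A.1. Suppose that $x\in\Sigma\cap B_{1/2}\setminus Z$ and that $dz$ has norm at least $\theta$ on $T_x\Sigma$. The curvature bound in that lemma shows that $\Sigma\cap B_{3/4}$ contains a graph through $x$, of slope at most $2/\theta$, over the disc of radius $c\theta^2r$ about $z(x)$. So, unless $z(x)$ lies on a dyadic grid line, $x$ lies in a maximal sheet of generation at most some $j_0(r,\theta)$.

The rest of $\Sigma\cap B_{1/2}$ has $dd^c|z|^2$-mass at most
$$\operatorname{area}(Z)+\theta^2\operatorname{area}(\Sigma\cap B_{1/2}),$$
whose expectation is at most $C(r^2+\theta^2)k^m$. Letting $k\to\infty$ and then $r,\theta\to0$ gives $(S-S')\wedge dd^c|z|^2=0$ on $B_{1/2}$.

Now $0\le S-S'\le S$, and $S$ has rank at most one. So $S-S'$ is a measurable multiple of $S$, and it vanishes by the choice of $z$.

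**Claim II:** $u$ is harmonic on $D\cap B_{1/2}$ for every $D$ in the support of some $\lambda_j$.

For $0\le\chi\in C_c^\infty(B_{1/2})$, Claim I gives
$$0=\int u\,dd^c\chi\wedge S=\sum_j\int\Big(\int_D\chi\,dd^c(u|_D)\Big)d\lambda_j(D).$$
The inner integrals are nonnegative, so the claim holds for almost every $D$. It extends to the supports by continuity of $u$.

The components of $D\cap B_{1/2}$ are discs, by the maximum principle. Thus $S$ is woven by harmonic discs. Their union carries $S\wedge\beta$, so by Lemma 2.6 it contains almost every point of rank $m$.

**Claim III:** If $n=2$, no two of these discs have an isolated intersection.

Fix a dyadic square $Q$ of generation $j$, and integrate over the sheets above $Q$ to define
$$u'=\int\log|w-g(z)|^2\,d\lambda_j(g)\quad\text{on }B_{1/2}\cap(Q\times\mathbb C).$$
Since $dd^cu'\le dd^cu$, we have $u=u'+u''$ with $u''$ psh. So $u'$ is harmonic on any harmonic disc $D_0$ in this set. Its Laplacian on $D_0$ is the integral of the zero divisors of $w-g(z)$, and hence almost every sheet above $Q$ misses $D_0$.

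By Hurwitz's theorem an isolated intersection persists for all nearby sheets. It therefore cannot occur for a sheet in the support of $\lambda_j$. ∎

### 5.2. Reduction to estimates on Bergman potentials

Let $V$ be a finite-dimensional Hilbert space of holomorphic functions on $B_2$ that contains the affine functions, and let $K$ be its kernel. Put
$$\kappa=\frac1k\log\frac K{k^m},\qquad\sigma=m!\,\sigma_m(\kappa_{i\bar j}),$$
where $\sigma_m$ is the $m$-th elementary symmetric function of the eigenvalues. Then $\sigma\,dV$ is a constant multiple of $(dd^c\kappa)^m\wedge\beta$.

Given $x$, choose an orthonormal basis $s_0,s_1,\dots$ with $s_i(x)=0$ for $i\ge1$ and $ds_i(x)=0$ for $i>n$. At $x$ we have $\partial\bar\partial\log K=K^{-1}\sum_{i=1}^nds_i\wedge\overline{ds_i}$. Hence
$$\sigma(x)=\frac{m!}{k^mK^m}\sum_{1\le i_1<\dots<i_m\le n}|ds_{i_1}\wedge\dots\wedge ds_{i_m}|^2>0. \tag{5.1}$$

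**Proposition 5.2.** *The hypothesis of Proposition 5.1 holds if, for each large $k$, the space $V$ can be chosen so that*

- *(a) $\kappa\to u$ uniformly on $B_2$,*
- *(b) $\int_{B_{5/4}}(dd^c\kappa)^n\le C/k$,*
- *(c) $\int_{B_{5/4}}\sigma\log^+\sigma\,dV\le C$.*

*Proof.* Let $f_1,\dots,f_m$ be independent standard complex Gaussian elements of $V$, and let $\Sigma$ be their common zero set. By Bertini's theorem, almost surely $\Lambda=df_1\wedge\dots\wedge df_m$ has no zero on $\Sigma$. The Poincaré–Lelong formula and independence give
$$\mathbb E[\Sigma]=(dd^c\log K)^m=k^m(dd^c\kappa)^m .$$
So (a) gives the first hypothesis.

The form $\Lambda$ is the contraction of $dx_1\wedge\dots\wedge dx_n$ with a holomorphic vector field tangent to $\Sigma$, of length $|\Lambda|$. The Gauss equation therefore gives $|\mathrm{II}|^2dA=4\pi\,dd^c\log|\Lambda|^2$ on $\Sigma$.

Put $Y=|\Lambda|^2/(k^mK^m)$, and take $0\le\chi\in C_c^\infty(B_{5/4})$ equal to $1$ on $B_1$. Integrating by parts on $\Sigma$,
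$$\frac1{4\pi}\int_\Sigma\chi|\mathrm{II}|^2dA=\int_\Sigma\log Y\,dd^c\chi+mk\int_\Sigma\chi\,dd^c\kappa .$$
The last term has expectation $mk^n\int\chi(dd^c\kappa)^n$, which is at most $Ck^m$ by (b).

For the other term, the density of $(f_1,\dots,f_m)(x)$ at zero is $(\pi K)^{-m}$, and the real Jacobian of this map is $|\Lambda|^2$. The Kac–Rice formula gives
$$\mathbb E\int_{\Sigma\cap B_{5/4}}|\log Y|\,dA=\frac{k^m}{\pi^m}\int_{B_{5/4}}\mathbb E_x\big(Y|\log Y|\big)\,dV,$$
where $\mathbb E_x$ is the expectation conditional on $x\in\Sigma$.

Under this conditioning the $df_j(x)$ are independent standard Gaussian combinations of $ds_1,\dots,ds_n$. Thus $\mathbb E_xY=\sigma(x)$ by (5.1). Also $\mathbb E_xY^2\le C_n\sigma^2$, because $\Lambda(x)$ is a polynomial of degree $m$ in $mn$ Gaussian variables. Since
$$Y|\log Y|\le1+Y\log^+\sigma+Y^2/\sigma,$$
we get $\mathbb E_x(Y|\log Y|)\le1+\sigma\log^+\sigma+C\sigma$. Its integral is bounded by (c). ∎

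## 6. Laminarity in the Sobolev Case

### 6.1. Pointwise bounds by the marginal function

For $f=(f_0,\dots,f_m)\in\mathcal H^n$, define the alternating $m$-form
$$W_f(e_1,\dots,e_m)=\det(f,\partial_{e_1}f,\dots,\partial_{e_m}f).$$

**Lemma 6.1.** *Let $v=|f|^2e^{-ku}$. On $B_3$ we have*
$$\log|f|^2\le k\Phi+\log v_\epsilon,\qquad\frac1n\log\frac{|W_f|^2}{k^m}\le k\Phi+\log v_\epsilon+C .$$

*Proof.* Fix $y\in B_3$ and $t<\epsilon$. The mean value and Jensen inequalities give, at $y$,
$$\log|f|^2\le ku_t+\log v_t\le ku_t+2n\log\frac\epsilon t+\log v_\epsilon. \tag{6.1}$$
Taking the infimum over $t$ gives the first bound.

For $e\in B_t$ let $[g]_e$ be the mean of $g(y+\zeta e)$ over $|\zeta|=1$. Let $G$ be holomorphic on the unit disc, with $2\operatorname{Re}G$ equal to the Poisson integral of $ku(y+\zeta e)$. Cauchy's estimate for $e^{-G(\zeta)}f(y+\zeta e)$ gives
$$|\partial_ef(y)-G'(0)f(y)|^2\le e^{k[u]_e}[v]_e .$$
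Subtracting multiples of the first column does not change a determinant. So Hadamard's inequality gives
$$\log|W_f(e_1,\dots,e_m)|^2\le\log|f|^2+\sum_{j=1}^m\big(k[u]_{e_j}+\log[v]_{e_j}\big).$$

Average this over $e_1,\dots,e_m\in B_t$. Every alternating $m$-form on $\mathbb C^n$ is $\det(\xi,\cdot)$ for some vector $\xi$. So by unitary invariance the left side averages to $\log|W_f|^2+2m\log t-C_n$. By Jensen's inequality and (6.1), the right side averages to at most $n(ku_t+\log v_t)$. As $\epsilon^2=1/k$, we obtain
$$\frac1n\log\frac{|W_f|^2}{k^m}\le ku_t+\Big(2n+\frac{2m}n\Big)\log\frac\epsilon t+\log v_\epsilon+C .$$
Taking the infimum over $t$ gives the second bound. ∎

### 6.2. Gaining a power of $k$

If $\int v\le1$, the trivial bound is $v_\epsilon\le Ck^n$. Maximality of $h$ lets us replace $k^n$ by $k^{n-1}$.

**Lemma 6.2.** *Let $g$ be psh on $B_3$, and let $v\ge0$ satisfy $\int_{B_4}v\,dV\le1$. If $g\le k\Phi+\log v_\epsilon$ on $B_3$, then*
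$$g\le kh+m\log k+C\quad\text{on }B_2 .$$

*Proof.* Fix $x\in B_2$ and use coordinates centred at $x$. By averaging, there is $R\in[\frac12,\frac34]$ for which the shell $A=\{R-\epsilon<|\zeta|<R+\epsilon\}$ satisfies $\int_Av\le8\epsilon$. For $\zeta\in A$ put
$$p_\zeta(y)=\operatorname{Re}\frac{\epsilon}{\epsilon+R-\langle y,\zeta/|\zeta|\rangle}.$$
For $|y|\le R$ the denominator has real part at least $\epsilon$, so $p_\zeta$ is positive and pluriharmonic there. If also $|y-\zeta|<\epsilon$, the denominator has modulus at most $3\epsilon$, and so $p_\zeta(y)\ge1/9$.

It follows that the positive pluriharmonic function
$$P(y)=1+\frac9{\operatorname{vol}(B_\epsilon)}\int_Av(\zeta)\,p_\zeta(y)\,dV(\zeta)$$
satisfies $P\ge v_\epsilon$ on the sphere $|y|=R$. On that sphere the psh function $g-\log P$ is at most $k\Phi\le kh$. Since $h$ is maximal in $B_3$, we have $g-\log P\le kh$ at the centre as well.

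Finally $p_\zeta(0)\le2\epsilon$, so $P(0)\le C\epsilon^{2-2n}=Ck^m$. ∎

Together, Lemmas 6.1 and 6.2 give
$$\widehat K\le Ck^me^{kh},\qquad|W_f|^2\le Ck^m\big(k^me^{kh}\big)^n\quad\text{on }B_2, \tag{6.2}$$
whenever the components of $f$ have norm at most one.

### 6.3. Synthesis

*Proof of the Main Theorem.* By Lemma 2.5 and Section 5, it remains to verify (a), (b) and (c) of Proposition 5.2.

By Dini's theorem there is a finite-dimensional subspace $V\subset\mathcal H$, containing the affine functions, whose kernel satisfies $K\ge\widehat K/2$ on $B_3$. In the basis used for (5.1), the tuple $f=(s_0,s_{i_1},\dots,s_{i_m})$ has $|W_f|^2=K|ds_{i_1}\wedge\dots\wedge ds_{i_m}|^2$ at $x$. So (5.1) and (6.2) give
$$\log\sigma\le nk(h-\kappa)+C\quad\text{on }B_2. \tag{6.3}$$

Multiplying the inner product of $V$ by a fixed constant changes $\kappa$ by $O(1/k)$ and leaves $\sigma$ unchanged. By Corollary 4.4(2) and (6.2), we may therefore assume that
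$$b_a\le\kappa\le h':=h+C/k\quad\text{on }H_a\cap B_2 .$$
By Proposition 4.2 and Corollary 4.4(1), the functions $u,b_a,\kappa,h'$ all lie within $\delta=C\log k/k$ of one another. This proves (a). Note that $\delta^2\le C/k$.

Take $0\le\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$, and put
$$J_a(\phi,\psi)=\int_{H_a}\chi\,(\phi-\psi)^+(dd^c\psi)^m .$$
We have $J_a(b_a,\kappa)=0$. So two applications of Lemma B.1(2) give
$$J_a(h',\kappa)\le C\big(J_a(h',b_a)+\delta^2\big)\le C\big(J_a(h',u)+J_a(u,b_a)+\delta^2\big).$$
The right side has integral at most $C/k$ over $\{|a|<2\}$, by Proposition 4.2 and Corollary 4.4(3). The same holds with any coordinate in place of $x_1$. Summing over the coordinates,
$$\int\chi\,(h'-\kappa)\,(dd^c\kappa)^m\wedge\beta\le\frac Ck .$$
Together with (6.3) and the local mass bound for $(dd^c\kappa)^m$, this proves (c).

Finally put $\Theta_j=(dd^c\kappa)^j\wedge(dd^cu)^{m-j}$ for $0\le j\le m$. By Lemma B.1(1), and since $\kappa,u\le h'$,
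$$\int_{H_a}\chi|\kappa-u|\,\Theta_j\le J_a(\kappa,u)+J_a(u,\kappa)+C\delta^2\le J_a(h',u)+J_a(h',\kappa)+C\delta^2 .$$
Integrating as before gives $\int_{B_{3/2}}|\kappa-u|\,\Theta_j\wedge\beta\le C/k$. Take $0\le\chi'\in C_c^\infty(B_{3/2})$ equal to $1$ on $B_{5/4}$. Since $(dd^cu)^n=0$,
$$\int\chi'(dd^c\kappa)^n=\sum_{j=0}^m\int(\kappa-u)\,dd^c\chi'\wedge\Theta_j\le\frac Ck ,$$
which is (b). ∎

## 7. The $C^2$ Case

A $C^2$ solution can be made convex in the transverse variable, and a disc through every point then comes from a Riemann–Hilbert problem. The method is classical [Le, Do1]. We include it because, for $n=2$, it gives the foliation asked for in [DGZ] on the open set where $dd^cu\ne0$.

**Theorem 7.1.** *Let $u$ be psh and $C^2$, with complex Hessian of rank $n-1$ everywhere. Then the harmonic discs form a Lipschitz foliation, and $\partial u$ is holomorphic along its leaves.*

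*Proof.* Centre the coordinates $(z,w)$ at a given point. After a linear change, subtraction of a pluriharmonic polynomial and a rescaling, we have $u=|w|^2+e$ on $\{|z|\le1,\ |w|\le4\}$, where $\eta=\|e\|_{C^2}$ is as small as we wish.

Let $\Pi_-$ be the projection onto negative frequencies on the unit circle. For $|a|<1$ consider
$$\mathcal W=\{w\in H^2:\ w(0)=a,\ \|dw/d\theta\|_{L^2}\le1\},\qquad\mathcal Tw=a-\overline{\Pi_-\,e_w(z,w(z))} .$$
The set $\mathcal W$ is closed in $L^2$, and its elements satisfy $|w|<3$. The map $\mathcal T$ is $C\eta$-Lipschitz in $L^2$, and $\|d(\mathcal Tw)/d\theta\|_{L^2}\le C\eta$. So it has a fixed point $w_a=a+O(\eta)$. The fixed point equation says that $p_a=u_w(z,w_a(z))$ extends holomorphically from the circle to the disc.

Let $L_0(z)$ be the harmonic extension of $u(z,w_a(z))$ from the circle, and put
$$L(z,w)=L_0(z)+2\operatorname{Re}\,p_a(z)\cdot(w-w_a(z)).$$
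This function is pluriharmonic. On $|z|=1$ we have $L\le u$ by convexity in $w$. On $|w|=4$ we have $u-L=|w-a|^2+O(\eta)>0$. So $L\le u$ throughout, by maximality.

On the graph of $w_a$, subharmonicity gives $u\le L$. Hence $u=L$ and $\partial u=\partial L$ there. By strict convexity in $w$, the graph is the whole zero set of $u-L\ge0$. So it contains every harmonic disc in $\{|z|<1,\ |w|<4\}$ that meets it.

Finally, the harmonic function $\operatorname{Re}\,(p_a-p_b)\cdot(w_a-w_b)$ is comparable to $|w_a-w_b|^2$. Harnack's inequality shows that $|w_a(z)-w_b(z)|$ is comparable to $|a-b|$ for $|z|<1/2$. Thus $(z,a)\mapsto(z,w_a(z))$ is bi-Lipschitz, and by invariance of domain it is a foliation chart about the origin. ∎

## Appendix A. Curves of Finite Total Curvature

The following combines the point-picking argument of Choi–Schoen [CS] with Fiala's area bound [Fi].

**Lemma A.1.** *Let $\Sigma$ be a smooth complex curve, closed in $B_1$, and let $0<r<1/8$. There is a set $Z\subset\Sigma$ with*
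$$\operatorname{area}(Z)\le C_nr^2\int_\Sigma|\mathrm{II}|^2$$
*such that, for $x\in\Sigma\cap B_{1/2}\setminus Z$, we have $|\mathrm{II}|\le2/r$ on the intrinsic ball $\mathcal B(x,r/2)$.*

*Proof.* Let $Z$ be the set of $x\in\Sigma\cap B_{1/2}$ at which the conclusion fails. For $x\in Z$, the function $(r-d(x,y))|\mathrm{II}(y)|$ on $\mathcal B(x,r)$ attains a maximum greater than $1$, say at $y$. Put $s=1/(2|\mathrm{II}(y)|)$. Then $\mathcal B(y,s)\subset\mathcal B(x,r)$, and $|\mathrm{II}|\le1/s$ on it.

So $\mathcal B(y,s)$ contains a holomorphic graph $g$, of slope at most $1$, over the disc of radius $cs$ in $T_y\Sigma$. The function $|g''|^2$ is subharmonic and comparable to $|\mathrm{II}|^2$. Hence $\int_{\mathcal B(x,r)}|\mathrm{II}|^2\ge c_n$.

Choose a maximal set $P\subset Z$ for which the balls $\mathcal B(x,r)$ are disjoint. Then $\#P\le C_n\int_\Sigma|\mathrm{II}|^2$, and $Z$ lies within distance $2r$ of $P$. Up to a null set, this neighbourhood of $P$ is covered exactly once by minimising geodesics from $P$, of lengths $\ell\le2r$.

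Along each geodesic the polar area density $\gamma$ satisfies $\gamma''=\frac12|\mathrm{II}|^2\gamma$, with $\gamma(0)=0$ and $\gamma'(0)=1$. Therefore
$$\int_0^\ell\gamma\le2r^2\Big(1+\frac12\int_0^\ell|\mathrm{II}|^2\gamma\Big).$$
Integrating over directions and summing over $P$ gives $\operatorname{area}(Z)\le4\pi r^2\,\#P+r^2\int_\Sigma|\mathrm{II}|^2$. ∎

## Appendix B. Local Energy Inequalities

These are localised forms of standard inequalities on compact Kähler manifolds. Let $U\subset\mathbb C^m$ be open, let $0\le\chi\in C_c^\infty(U)$, and put $J(\phi,\psi)=\int\chi(\phi-\psi)^+(dd^c\psi)^m$.

**Lemma B.1.** *Let $\phi,\psi,\vartheta$ be bounded continuous psh functions on $U$ that lie within $\delta$ of one another.*

1. *For $0\le j\le m$,*
$$\int\chi(\phi-\psi)^+(dd^c\phi)^j\wedge(dd^c\psi)^{m-j}\le J(\phi,\psi)+C\delta^2 .$$
2. *If $\psi\le\phi$, then*
$$J(\phi,\psi)\le2^{m+1}J(\phi,\vartheta)+2J(\vartheta,\psi)+C\delta^2 .$$

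*The constant depends only on the sup norms of the functions, on $\|\chi\|_{C^2}$, and on the diameter of $\operatorname{supp}\chi$ and its distance to $\partial U$.*

*Proof.* By mollification we may assume that the functions are smooth. Put $g=\phi-\psi$, and let $\Theta$ be a product of $m-1$ factors, each equal to $dd^c\phi$ or $dd^c\psi$. Since $dd^c(g^+)^2\ge2g^+dd^cg$,
$$\int\chi\,g^+dd^cg\wedge\Theta\le\frac12\int(g^+)^2\,dd^c\chi\wedge\Theta\le C\delta^2 .$$
So a factor $dd^c\phi$ can be replaced by $dd^c\psi$ at a cost of $C\delta^2$. Repeating this proves (1).

For (2) put $\mu=(\phi+\psi)/2\le\phi$. Then $\phi-\psi=2(\mu-\vartheta)+2(\vartheta-\psi)$ and $(dd^c\psi)^m\le2^m(dd^c\mu)^m$. Hence
$$J(\phi,\psi)\le2^{m+1}\int\chi(\mu-\vartheta)^+(dd^c\mu)^m+2J(\vartheta,\psi).$$
By (1) the integral is at most $J(\mu,\vartheta)+C\delta^2\le J(\phi,\vartheta)+C\delta^2$. ∎
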